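\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Minimal energy and universal optimality of spherical codes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an error $o(N)$, the minimal potential energy of $N$ points on the unit sphere of $\R^n$ when $N$ grows like any non-integer power of $n$. For every absolutely monotone potential the answer is the universal lower bound of Boyvalenkov, Dragnev, Hardin, Saff and Stoyanova, and one code attains it to this accuracy for all potentials at once. Exact universal optimality behaves very differently. We prove that in all large dimensions the only universally optimal codes with at most $(1-\varepsilon)n^{4/3}$ points are the regular simplices and the cross polytope. Both the exponent and the constant are best possible. We also show that for every integer $k\ge2$ there are no universally optimal codes with cardinality between $Kn^k$ and $n^{k+1/4}/K$, where $K$ depends only on $k$.
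\end{abstract}

\maketitle

\section{Introduction}

The distribution of repelling particles on a sphere is a meeting point of potential theory, coding theory and numerical integration. Linear programming gives a lower bound for their energy in every dimension and for every number of particles, but the true minimum is known in very few cases. In this article we answer two questions in high dimensions, for wide ranges of cardinalities: how close the lower bound is to the minimum, and whether a single configuration can be optimal for all potentials.

A {\em spherical code} is a finite subset $C$ of the unit sphere $\Sp^{n-1}\subset\R^n$. For a function $h:[-1,1)\to\R$ put
\[
E(C;h):=\sum_{x,y\in C,\ x\ne y}h(\ip xy),\qquad
\mathcal E(n,N;h):=\inf\{E(C;h): C\subset\Sp^{n-1},\ |C|=N\}.
\]
We consider {\em absolutely monotone} potentials, those with $h^{(j)}\ge0$ on $[-1,1)$ for all $j\ge0$. They include the Riesz and Gauss potentials and, up to an additive constant, the logarithmic one. Following Cohn and Kumar \cite{CK}, a code is {\em universally optimal} if it attains $\mathcal E(n,N;h)$ for all of them.

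Building on the work of Levenshtein \cite{Lev}, Boyvalenkov, Dragnev, Hardin, Saff and Stoyanova \cite{ULB} obtained a {\em universal lower bound} (ULB) for $\mathcal E(n,N;h)$. It is attained by the sharp configurations of \cite{CK}, and the tables in \cite{ULB} show it to be close to the best known energies in dimension four. Its behavior as $n\to\infty$ was studied in \cite{Des}, and improvements by polynomials of higher degree were found in \cite{Lift}. Matching constructions have been lacking. For $N$ between $n^k$ and $n^{k+1}$ the ULB corresponds to a spherical design of strength $2k+1$, whereas the general constructions of such designs in \cite{Kup,Dil}, even with weights, need nearly twice the exponent of $n$.

We show that the ULB is nevertheless asymptotically sharp. In particular, if $N=n^{\beta+o(1)}$ with $\beta>1$ not an integer, and $h$ has at most a power singularity at $1$, then
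\begin{equation}\label{intro}
\mathcal E(n,N;h)=I_n(h)N^2-N\sum_{j=0}^{2\lfloor\beta\rfloor+1}\frac{h^{(j)}(0)}{j!}+o(N),
\end{equation}
where $I_n(h)$ is the energy of the uniform probability measure. In a fixed dimension, the constant in the term that follows $I_n(h)N^2$ is tied to the crystallization problem and is known only in exceptional cases (see \cite{BHS}).

The known universally optimal codes include the sharp configurations, the $600$-cell \cite{CK} and a code of $288$ points in $\R^{16}$ \cite{CLL}. They have been classified for $n\le3$ by means of a theorem of Leech \cite{Lee}. Cohn and Kumar classified those with $N\le 2n$ in every dimension. For $N>2n$ there are the computer searches of Ballinger et al.\ \cite{BBCGKS}, and individual cases such as $(n,N)=(4,24)$ have been excluded \cite{CY}. For large $n$ we extend the classification from $N\le2n$ to $N\le(1-\varepsilon)n^{4/3}$ and find nothing new. The range cannot be enlarged, since generalized quadrangles give universally optimal codes with $N\sim n^{4/3}$.

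Section 2 recalls the ULB and prepares the two ingredients of our construction. Theorem \ref{main}, the first main result, is a quantitative form of \eqref{intro}. Theorem \ref{window} shows that cardinalities of order $n^k$ have to be excluded from it. In Section 4 we use the construction to obtain infinitely many ranges of cardinalities without universally optimal codes (Theorem \ref{gaps}). The second main result, the classification, is Theorem \ref{class}.

\section{Linear programming framework and randomized quadrature rules}

Throughout, $k\ge1$ is a fixed integer. The letter $K$ denotes positive constants that depend only on $k$ and may change from line to line.

\subsection{Moments and the universal lower bound}

Let $\sigma_n$ be the uniform probability measure on $\Sp^{n-1}$, and let $I_n(f):=\int f(\ip xy)\,d\sigma_n(x)$, which does not depend on $y\in\Sp^{n-1}$. Then $I_n(t^j)=0$ for odd $j$ and $I_n(t^{2j})\le(2j-1)!!\,n^{-j}$. Put $\mu_j:=\int x^{\otimes j}d\sigma_n(x)$. For a code $C$ of $N$ points define
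\[
S_j(C):=\sum_{x\ne y}\ip xy^j,\qquad V_j(C):=\Big\|\sum_{x\in C}(x^{\otimes j}-\mu_j)\Big\|^2 .
\]
Thus $C$ is a spherical $\tau$-design if and only if $V_1=\dots=V_\tau=0$. Expanding the square gives
\begin{equation}\label{SV}
S_j(C)=N^2I_n(t^j)-N+V_j(C).
\end{equation}
Hence, for a polynomial $f(t)=\sum_j a_jt^j$,
\begin{equation}\label{poly}
E(C;f)=N^2I_n(f)-Nf(1)+\sum_{j\ge1}a_jV_j(C).
\end{equation}

Let $D(n,\tau)$ be the Delsarte--Goethals--Seidel bound \cite{DGS} for $\tau$-designs, so that
\[
D(n,2k+1)=2\binom{n+k-1}{k},\qquad D(n,2k+2)=\binom{n+k}{k+1}+\binom{n+k-1}{k}.
\]
Suppose that $D(n,2k+1)<N\le D(n,2k+2)$. Levenshtein's quadrature rule \cite{Lev} has nodes $-1\le\alpha_0<\dots<\alpha_k<1$ and positive weights $\rho_i$ such that
\begin{equation}\label{quad}
I_n(f)=\frac{f(1)}N+\sum_{i=0}^k\rho_if(\alpha_i)\qquad\text{whenever }\deg f\le2k+1 .
\end{equation}

\begin{theorem}[{\cite[Theorem 3.1]{ULB}}]\label{ulb}
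For such $N$ and every absolutely monotone $h$,
\[
\mathcal E(n,N;h)\ge R_{2k+1}(n,N;h):=N^2\sum_{i=0}^k\rho_ih(\alpha_i).
\]
\end{theorem}

\subsection{Randomized BCH quadrature}

Let $Q$ be a power of $2$ and let $\chi(\xi)=(-1)^{\operatorname{Tr}\xi}$ be the canonical additive character of $\F_Q$. For $a\in\F_Q^k$ put $f_a(\xi)=a_1\xi+a_2\xi^3+\dots+a_k\xi^{2k-1}$. Call a subset of $\F_Q^*$ {\em null} if its power sums of orders $1,3,\dots,2k-1$ vanish. We need two classical facts \cite[Chapters 7 and 9]{MS}. By the BCH bound, two distinct null sets differ in at least $2k+1$ elements. By the Carlitz--Uchiyama bound,
\begin{equation}\label{weil}
\Big|\sum_{\xi\in\F_Q}\chi(f_a(\xi))\Big|\le(2k-2)\sqrt Q\qquad(a\ne0).
\end{equation}

Let $m<Q/2$. Choose, uniformly and independently, a sequence $\xi=(\xi_1,\dots,\xi_m)$ of distinct elements of $\F_Q^*$ and a vector $\delta\in\{\pm1\}^m$. Define
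\[
\epsilon^a:=\big(\delta_i\,\chi(f_a(\xi_i))\big)_{i=1}^m,\qquad a\in\F_Q^k .
\]
Each $\epsilon^a$ is uniform on $\{\pm1\}^m$, also conditionally on $\xi$. Let $U^a$, $a\in\F_Q^k$, be independent copies of an auxiliary random vector $U$, independent of $(\xi,\delta)$. The next lemma is a variant of Owen's variance formula for randomized orthogonal arrays \cite{Owe}. BCH codes were applied to exact cubature by Kuperberg \cite{Kup}.

\begin{lemma}\label{var}
Let $\epsilon$ be uniform on $\{\pm1\}^m$ and independent of $U$. Let $F(\epsilon,U)$ be a bounded function with values in a Euclidean space and with mean zero. For every vector-valued polynomial $P$ of degree at most $2k$,
\[
\E\Big\|\sum_{a\in\F_Q^k}F(\epsilon^a,U^a)\Big\|^2\le 2^kk!\,Q^k\;\E\|F(\epsilon,U)-P(\epsilon)\|^2 .
\]
\end{lemma}

\begin{proof}
Write $F=F_0+F_1$, where $F_0=\E[F\mid\epsilon]=\sum_{T\ne\emptyset}c_T\prod_{i\in T}\epsilon_i$. Given $(\xi,\delta)$, the vectors $F_1(\epsilon^a,U^a)$ are independent and centered. The sum $\sum_a\prod_{i\in T}\epsilon_i^a$ equals $Q^k\prod_{i\in T}\delta_i$ if $\{\xi_i:i\in T\}$ is null, and vanishes otherwise. Averaging over $\delta$, we find that the left-hand side equals
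\[
Q^k\,\E\|F_1\|^2+Q^{2k}\sum_{T\ne\emptyset}\pi_{|T|}\|c_T\|^2,
\]
where $\pi_w$ is the proportion of null sets among the $w$-subsets of $\F_Q^*$.

We have $\pi_w=0$ for $1\le w\le2k$. For $2k<w\le m$, a set of size $w-k$ lies in at most one null set of size $w$. Therefore
\[
\pi_w\le\frac{\binom{Q-1}{w-k}}{\binom{Q-1}{w}\binom wk}=\binom{Q-1-w+k}{k}^{-1}\le\frac{2^kk!}{Q^k}.
\]
It remains to note that $\E\|F-P\|^2\ge\E\|F_1\|^2+\sum_{|T|>2k}\|c_T\|^2$.
\end{proof}

\subsection{Codes from Hermitian forms}

Lemma \ref{var} will control $V_1,\dots,V_{2k}$. Adding antipodal points would make $V_{2k+1}$ vanish, but would contribute $N$ to $S_{2k+2}$, which is too much. We replace the antipodal pair by a standard spherical embedding of the Hermitian forms graph (see \cite[Section 9.5]{BCN}).

\begin{lemma}\label{herm}
Let $q$ be a power of $2$ and $r=q^{2k+2}$. There is a code $Z\subset\Sp^{r-1}$ with $|Z|=q^{(k+1)^2}$ such that $|\ip z{z'}|\le1/q$ for $z\ne z'$ and
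\[
V_{2k+1}(Z)+S_{2k+2}(Z)\le K|Z|/q .
\]
\end{lemma}

\begin{proof}
Let $d=k+1$ and let $\chi_q$ be the canonical additive character of $\F_q$. To each Hermitian $d\times d$ matrix $A$ over $\F_{q^2}$ assign the unit vector $z_A=q^{-d}(\chi_q(v^*Av))_{v\in\F_{q^2}^d}$. Hermitian forms can be diagonalized, and $\sum_{v\in\F_{q^2}}\chi_q(bv^{q+1})=-q$ for $b\in\F_q^*$. Hence
\[
\ip{z_A}{z_{A'}}=(-q)^{-\operatorname{rank}(A-A')}.
\]
Let $\nu_i$ be the number of Hermitian matrices of rank $i$. Then $\nu_1=(q^{2d}-1)/(q+1)$. Choosing the kernel and then the form on the quotient gives $\nu_i\le Kq^{2i(d-i)+i^2}$. Consequently
\[
\frac{V_{2k+1}(Z)}{|Z|}=\sum_{i=0}^d\nu_i(-q)^{-i(2d-1)}\le1-\nu_1q^{1-2d}+K\sum_{i=2}^dq^{i-i^2}\le\frac Kq ,
\]
and $S_{2k+2}(Z)/|Z|=\sum_{i\ge1}\nu_iq^{-2di}\le K\sum_{i\ge1}q^{-i^2}\le K/q$.
\end{proof}

\section{Asymptotic sharpness of the universal lower bounds}

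We measure the distance of $N$ from the neighboring powers of $n$, and the quality of a code, by
\[
\Lambda:=\min\Big\{\frac N{n^k},\frac{n^{k+1}}N\Big\},\qquad
\Delta_k(C):=\sum_{j=1}^{2k+1}V_j(C)+S_{2k+2}(C).
\]
Note that $\Lambda\le\sqrt n$. For independent uniform points each $V_j$ has mean close to $N$.

\subsection{Codes with small moments}

\begin{proposition}\label{constr}
There are positive constants $c$, $K$, $\Lambda_0$, depending only on $k$, with the following property. If $\Lambda\ge\Lambda_0$, then some code $C\subset\Sp^{n-1}$ of cardinality $N$ satisfies $|\ip xy|\le1/2$ for all $x\ne y$ and
\[
\Delta_k(C)\le KN\Lambda^{-c}.
\]
\end{proposition}

We shall build random points that are exactly uniform on the sphere, yet close to linear functions of random signs. Their tensor powers of order at most $2k$ are then close to polynomials that the BCH rule integrates exactly.

\begin{proof}
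{\em Step 1: the construction.} For a power $q\ge4$ of $2$, take $Z$ and $r$ from Lemma \ref{herm} and put $M=q^2|Z|^2$. The numbers $r$ and $M$ are fixed powers of $q$. So for suitable $c$ and $\Lambda_0$ we can choose $q$ with
\begin{equation}\label{param}
q\ge\Lambda^c/2,\qquad q\,(4rM)^{k+1}\le\Lambda .
\end{equation}
In particular $M^2\le\sqrt n$. Let $m=nrM$, and let $Q$ be the power of $2$ with $2m<Q\le4m$.

Let $X$ be the sum of $M$ independent uniform signs divided by $\sqrt M$. By the central limit theorem in the quadratic Wasserstein distance \cite{Rio}, $X$ can be coupled with a standard normal variable $G$ so that
\begin{equation}\label{couple}
\E(G-X)^2\le K/M .
\end{equation}
We realize $G$ as a function of $X$ and of an independent variable uniform on $[0,1]$.

Split the $m$ coordinates of $\epsilon$ into $nr$ groups of size $M$. Apply this coupling to each group, with independent uniform variables that together form $U$. From now on $X$ and $G$ denote the resulting $n\times r$ matrices. The matrix $X$ is linear in $\epsilon$, and $G$ has independent standard normal entries. For $z\in Z$ set
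\[
u_z=\frac{Gz}{\sqrt n},\qquad x_z=\frac{u_z}{|u_z|},\qquad y_z=\frac{Xz}{\sqrt n}.
\]
Each $x_z$ has distribution $\sigma_n$. A superscript $a$ will indicate evaluation at $(\epsilon^a,U^a)$.

A {\em block} is the family of points $x_z^a$, where $a\in\F_Q^k$ and $z\in Z$. By \eqref{param}, its size $N_0=Q^k|Z|$ is at most $N/q$. Let $C$ consist of $\lfloor N/N_0\rfloor$ independent blocks and fewer than $N_0$ further independent uniform points, $N$ points in all.

\smallskip
{\em Step 2: inner products.} For two members $x,x'$ of $C$ put $\theta=\ip z{z'}$ if they are $x^a_z$ and $x^a_{z'}$, from one block and with the same $a$. Put $\theta=0$ otherwise. We claim that, in the $L^p$ norm with $p=8k+12$,
\begin{equation}\label{Lp}
\|\ip x{x'}-\theta\|_p\le K\sqrt{M/n}.
\end{equation}
We use repeatedly that a sum of $n$ independent centered variables with bounded moments of a fixed even order has norm $O(\sqrt n)$ of that order.

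For independent points \eqref{Lp} follows from the bound on $I_n(t^p)$. Within a block we have $|x_z-u_z|\le\big||u_z|^2-1\big|$, and the right-hand side has $L^{2p}$ norm at most $K/\sqrt n$. So we may replace $x^a_z$ by $u^a_z$. If the two superscripts agree, $\ip{u^a_z}{u^a_{z'}}$ is an average of $n$ independent products of standard normal variables, each with mean $\theta$, and \eqref{Lp} follows.

Now let $a\ne a'$ and condition on $\xi$. Then $\ip{u^a_z}{u^{a'}_{z'}}$ is again an average of $n$ independent products of two standard normal variables. It therefore differs from its conditional mean by at most $K/\sqrt n$ in $L^p$. That mean equals
\[
\frac1n\sum_{l=1}^rz_lz'_l\sum_{i=1}^n\psi(\eta_{il}).
\]
Here $\eta_{il}\in\{\pm1\}^M$ lists the values of $\chi\circ f_{a+a'}$ at the elements of $\xi$ in the group $(i,l)$. The function $\psi$ is $\psi(\eta)=\E_\omega[\phi(\omega)\phi(\omega\eta)]$, where $\phi(\omega)$ is the conditional mean of an entry of $G$ given its $M$ signs $\omega$. Clearly $|\psi|\le1$, and $\psi$ has mean zero on $\{\pm1\}^M$. Since $\sum_l|z_lz_l'|\le1$, it suffices to show that $\|\sum_i\psi(\eta_{il})\|_p\le K\sqrt L$ for fixed $l$, where $L=nM$.

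The $L$ signs involved are sampled without replacement from a population whose mean is at most $K/\sqrt Q\le K/\sqrt L$ in absolute value, by \eqref{weil}. Let $H$ be the number of plus signs among them. Its central moments of even order are at most those for sampling with replacement \cite[Theorem 4]{Hoe}, so $\|H-L/2\|_p\le K\sqrt L$. The same holds for the number $H'$ of plus signs among $L$ independent uniform signs. Both sign vectors are exchangeable. Placing the plus signs first in a common random ordering couples them so that they differ in $|H-H'|$ places. Passing to the independent signs thus changes $\sum_i\psi(\eta_{il})$ by at most $2|H-H'|$, and turns it into a sum of $n$ independent bounded centered variables. This proves \eqref{Lp}.

\smallskip
{\em Step 3: moments of a block.} Apply Lemma \ref{var} to $F=\sum_{z\in Z}(x_z^{\otimes j}-\mu_j)$. For $j\le2k$ take $P=\sum_z(y_z^{\otimes j}-\mu_j)$. The entries of $G-X$ are independent and centered, so \eqref{couple} gives
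\[
\E|x_z-y_z|^2\le2\E|x_z-u_z|^2+2\E|u_z-y_z|^2\le K/M .
\]
The moments of $|y_z|$ are bounded by Khintchine's inequality. By the Cauchy--Schwarz inequality,
\[
\E\|x_z^{\otimes j}-y_z^{\otimes j}\|^2\le j^2\,\E\big[|x_z-y_z|(1+|y_z|)^{2j-1}\big]\le K/\sqrt M .
\]
Hence $\E\|F-P\|^2\le K|Z|^2/\sqrt M=K|Z|/q$. For $j=2k+1$ take $P=0$. By \eqref{Lp} and Lemma \ref{herm},
\[
\E\|F\|^2=\sum_{z,z'}\E\ip{x_z}{x_{z'}}^{2k+1}\le V_{2k+1}(Z)+K|Z|^2\sqrt{M/n}\le K|Z|/q .
\]
So a block has $\E V_j\le KN_0/q$ for all $j\le2k+1$.

\smallskip
{\em Step 4: conclusion.} Variances of independent vectors add, so $\E V_j(C)\le KN/q+N_0\le KN/q$. By \eqref{Lp}, Lemma \ref{herm} and \eqref{param},
\[
\E S_{2k+2}(C)\le\frac{KN}q+KN^2\Big(\frac Mn\Big)^{k+1}\le\frac{KN}q+\frac{KNM^{k+1}}\Lambda\le\frac{KN}q .
\]
Thus $\Delta_k(C)\le KN/q$ with probability at least $1/2$. Since $|\theta|\le1/4$ for distinct members, the probability that some pair has $|\ip x{x'}|>1/2$ is at most $KN^2(M/n)^{p/2}\le Kn^{2k+2-p/4}=K/n$. This is less than $1/2$ if $\Lambda_0$ is large, so some outcome has both required properties.
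\end{proof}

\subsection{Main theorem}

For an absolutely monotone $h$ write
\[
T_h(t):=\sum_{j=0}^{2k+1}\frac{h^{(j)}(0)}{j!}\,t^j,\qquad |h|_k:=\max_{1\le j\le2k+2}\frac{h^{(j)}(1/2)}{j!},
\]
and put $L(n,N;h):=N^2I_n(T_h)-NT_h(1)$.

\begin{theorem}\label{main}
For every $k\ge1$ there are positive constants $c$, $K$, $\Lambda_0$ with the following property. Whenever $\Lambda=\min\{N/n^k,n^{k+1}/N\}\ge\Lambda_0$, there is a code $C\subset\Sp^{n-1}$ of cardinality $N$ such that, for every absolutely monotone $h$,
\[
L(n,N;h)\le R_{2k+1}(n,N;h)\le\mathcal E(n,N;h)\le E(C;h)\le L(n,N;h)+K|h|_k\,N\Lambda^{-c}.
\]
\end{theorem}

\begin{remark}
The code does not depend on $h$, just as the nodes of the ULB do not. The theorem also limits all refinements of the ULB. Neither polynomials of higher degree nor semidefinite programming can raise it by more than $K|h|_kN\Lambda^{-c}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
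If $\Lambda_0>(k+1)!$, then $D(n,2k+1)<N\le D(n,2k+2)$. Since $h^{(2k+2)}\ge0$, Taylor's formula gives $T_h\le h$ on $[-1,1)$. By \eqref{quad},
\[
L(n,N;h)=N^2\sum_i\rho_iT_h(\alpha_i)\le R_{2k+1}(n,N;h).
\]
The second inequality is Theorem \ref{ulb}, and the third is trivial. Let $C$ be the code of Proposition \ref{constr}. For $|t|\le1/2$ we have $h(t)\le T_h(t)+|h|_kt^{2k+2}$, and the nonconstant coefficients of $T_h$ are at most $|h|_k$. So \eqref{poly} yields $E(C;h)\le L(n,N;h)+|h|_k\Delta_k(C)$.
\end{proof}

\subsection{Discussion and examples}

\begin{corollary}\label{asym}
Let $h$ be absolutely monotone with $h(t)=O((1-t)^{-b})$ for some $b\ge0$. Let $n\to\infty$ and $N=n^{\beta+o(1)}$, where $k<\beta<k+1$. Then, for some $\gamma=\gamma(\beta)>0$,
\[
\mathcal E(n,N;h)=I_n(h)N^2-T_h(1)N+O(Nn^{-\gamma}).
\]
\end{corollary}

\begin{proof}
We may take $b$ to be an integer. Then $0\le h(t)-T_h(t)=O(t^{2k+2}(1-t^2)^{-b})$ on $(-1,1)$. The density defining $I_n$ is proportional to $(1-t^2)^{(n-3)/2}$, with a normalizing factor of order $\sqrt n$. Hence $I_n(h-T_h)=O(I_{n-2b}(t^{2k+2}))=O(n^{-k-1})$. Replacing $I_n(T_h)$ by $I_n(h)$ in Theorem \ref{main} therefore costs $O(N/\Lambda)$.
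\end{proof}

\begin{example}
For the logarithmic potential $-\log(1-t)$, the Riesz potential $(2-2t)^{-s/2}$ and the Gauss potential $e^{2t-2}$, the constant $T_h(1)$ equals, respectively,
\[
\sum_{j=1}^{2k+1}\frac1j,\qquad 2^{-s/2}\binom{s/2+2k+1}{2k+1},\qquad e^{-2}\sum_{j=0}^{2k+1}\frac{2^j}{j!}.
\]
For the expected energy of independent uniform points the corresponding constant is only $h(0)$.
\end{example}

We do not determine the constant when $N$ has the exact order $n^k$. The next theorem shows that it is then in general not given by the ULB. The nodes $\alpha_i$ in this regime were also investigated in \cite{Des}.

\begin{theorem}\label{window}
Suppose that all derivatives of $h$ are positive on $[-1,1)$. If $n\to\infty$ and $k!\,N/n^k\to\lambda\in(2,\infty)$, then
\[
\liminf\frac{\mathcal E(n,N;h)-R_{2k+1}(n,N;h)}N>0 .
\]
\end{theorem}

\begin{proof}
We first locate the nodes. Consider the measure with masses $\rho_i$ at the points $\sqrt n\,\alpha_i$. By \eqref{quad}, its moments of order at most $2k-1$ tend to those of the normal law, its moment of order $2k$ is bounded, and its moment of order $2k+1$ tends to $-\infty$. Hence $\sqrt n\,\alpha_0\to-\infty$. Every weak limit thus has at most $k$ atoms, and so is the $k$-point Gauss--Hermite rule. It follows that $\sqrt n\,\alpha_1,\dots,\sqrt n\,\alpha_k$ tend to the zeros of the monic Hermite polynomial $\mathrm{He}_k$.

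Let $P=P_k^{(n)}$ be the Gegenbauer polynomial with $P(1)=1$, and let $r_k\sim n^k/k!$ be the dimension of the space of spherical harmonics of degree $k$. Then $I_n(P^2)=1/r_k$. Moreover, $P(t)\to t^k$ and $n^{k/2}P(t/\sqrt n)\to\mathrm{He}_k(t)$ coefficientwise. Applying \eqref{quad} to $P^2$ and $tP^2$ gives
\[
N\rho_0P(\alpha_0)^2\to\lambda-1,\qquad N\rho_0\alpha_0P(\alpha_0)^2\to-1 .
\]
So $\alpha_0\to-u$, where $u=1/(\lambda-1)\in(0,1)$.

Suppose that $E(C;h)\le R_{2k+1}+o(N)$ along a sequence of codes. Let $f=\sum a_jt^j$ be the Hermite interpolant of $h$ with double nodes $\alpha_0,\dots,\alpha_k$. By \eqref{poly} and \eqref{quad},
\[
E(C;h)-R_{2k+1}=\sum_{j=1}^{2k+1}a_jV_j(C)+E(C;h-f).
\]
By Newton's formula, $f$ tends to a constant plus a positive combination of $t,\dots,t^{2k}$ and $t^{2k}(t+u)$. So $a_1,\dots,a_{2k+1}$ have positive limits. Also $h-f$ is at least a fixed positive multiple of $\prod_i(t-\alpha_i)^2$. Hence $V_j(C)=o(N)$ for $j\le2k+1$. Moreover, for a fixed small $\delta>0$, only $o(N)$ pairs have an inner product at distance more than $\delta$ from $\{0,-u\}$. Let $Y$ be the set of the $o(N)$ points that occur in such pairs.

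By the addition formula, the matrix $\Gamma=(P(\ip xy))_{x,y\in C}$ has rank at most $r_k$. Its trace is $N$. Let $\Pi$ be an orthogonal projection of rank $r_k$ with $\Pi\Gamma=\Gamma$. In the Hilbert--Schmidt norm, \eqref{poly} gives
\[
\Big\|\Gamma-\frac N{r_k}\Pi\Big\|^2=\|\Gamma\|^2-\frac{N^2}{r_k}=o(N).
\]
The rows of $\Pi$ have length at most $1$, so $\sum_{x\in Y}\sum_y\Gamma_{xy}^2=o(N)$. Therefore only $o(N)$ pairs with $|\ip xy|>\delta$ meet $Y$.

Let $x\notin Y$, and suppose that $w$ points $y\notin Y$ satisfy $|\ip xy+u|\le\delta$. Their mutual inner products are at most $\delta$. Estimating the length of their sum in two ways gives $w^2(u-\delta)^2\le w+\delta w^2$. Consequently
\[
N-V_{2k+1}=-S_{2k+1}\le\delta S_{2k}+N\frac{(u+\delta)^{2k+1}}{(u-\delta)^2-\delta}+o(N).
\]
By \eqref{SV}, $S_{2k}=O(N)$. Letting $n\to\infty$ and then $\delta\to0$, we obtain $1\le u^{2k-1}$, a contradiction.
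\end{proof}

\section{Necessary conditions for universal optimality}

Let $s=s(C)$ be the largest inner product between distinct points of $C$. If $\ip xy=s$, we call $y$ a {\em contact} of $x$ and write $x\sim y$. All codes in this section have $N>2n$, so $s>0$ by Rankin's bound. For any $x\in C$ and weights $\omega_y\ge0$ we then have
\begin{equation}\label{oneside}
\Big(\sum_{y\ne x}\omega_y\ip xy\Big)^2\le\Big|\sum_{y\ne x}\omega_yy\Big|^2\le\sum_{y\ne x}\omega_y^2+s\Big(\sum_{y\ne x}\omega_y\Big)^2 .
\end{equation}

\subsection{First and second order conditions}

Parts (a) and (b) of the next lemma are well known \cite{CK,CEKS}. Part (c) is of the same kind as the stress test for tensegrity frameworks \cite{CW}.

\begin{lemma}\label{nec}
Let $C\subset\Sp^{n-1}$ be universally optimal with $|C|>2n$.
\begin{enumerate}
\item[(a)] No code in $\Sp^{n-1}$ with at least $|C|$ points has a smaller value of $s$.
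\item[(b)] For all $x\in C$ and all $t$, the sum of the points $y\in C$ with $\ip xy=t$ is a multiple of $x$.
\item[(c)] If vectors $v_x\perp x$ satisfy $\ip{v_x}y+\ip x{v_y}=0$ whenever $x\sim y$, then
\[
\sum_{(x,y):\,x\sim y}\big(\ip{v_x}{v_y}-s|v_x|^2\big)\ge0 .
\]
\item[(d)] A point that has a contact has at least $n$ contacts.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the potentials $h(t)=(1+t)^\ell$. Letting $\ell\to\infty$ gives (a). The gradient of the energy vanishes, so $\sum_{y\ne x}(1+\ip xy)^{\ell-1}(y-\ip xyx)=0$ for all $\ell\ge1$. Polynomial interpolation gives (b).

For (c), move each $x$ to $(x+\zeta v_x)/|x+\zeta v_x|$. The inner product $t=\ip xy$ becomes $t+a\zeta+b\zeta^2+O(\zeta^3)$, where
\[
a=\ip{v_x}y+\ip x{v_y},\qquad b=\ip{v_x}{v_y}-\tfrac t2(|v_x|^2+|v_y|^2).
\]
Minimality gives $\sum_{x\ne y}(h'(t)b+h''(t)a^2/2)\ge0$. Divide by $\ell(1+s)^{\ell-1}$ and let $\ell\to\infty$. Only the pairs $x\sim y$ survive, and for them $a=0$.

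For (d), note that $x$ lies in the span of its contacts, by (b) and $s>0$. If this span were a proper subspace, a nonzero $v_x$ orthogonal to it, with $v_y=0$ for $y\ne x$, would violate (c).
\end{proof}

\subsection{Forbidden cardinalities}

A universally optimal code must do as well as the codes of Section 3. This forces it to have a large inner product.

\begin{lemma}\label{large}
Let $C\subset\Sp^{n-1}$ be universally optimal with $N$ points. Then, for fixed $k$ and $\Lambda\to\infty$,
\[
(2k-1)!!\,\frac N{n^k}\sqrt{s(C)}\ge1-o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{poly}, the energy of an $N$-point code for the potential $(1+t)^{2k+2}$ is a constant plus $\sum_{j=1}^{2k+1}\binom{2k+2}jV_j+S_{2k+2}$. Comparing $C$ with the code of Proposition \ref{constr}, we get $\Delta_k(C)=o(N)$. Now use \eqref{oneside} with $\omega_y=\ip xy^{2k}$, take square roots and sum over $x$. By the Cauchy--Schwarz inequality,
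\[
N-V_{2k+1}=-S_{2k+1}\le\sqrt{NS_{4k}}+\sqrt s\,S_{2k}.
\]
Here $S_{4k}\le S_{2k+2}=o(N)$, and $S_{2k}\le(2k-1)!!\,N^2/n^k$ by \eqref{SV}.
\end{proof}

\begin{theorem}\label{gaps}
For every $k\ge2$ there is a constant $K_k$ such that no code in $\Sp^{n-1}$ of cardinality $N$ is universally optimal when
\[
K_k\,n^k\le N\le n^{k+1/4}/K_k .
\]
\end{theorem}

\begin{proof}
In this range $\Lambda\ge K_k$ and $n\ge K_k^8$. Let $Q$ be the power of $2$ in $(n/2,n]$. Consider the vectors $Q^{-1/2}(\chi(f_a(\xi)))_{\xi\in\F_Q}$ of Section 2.2, with $k+1$ in place of $k$. By \eqref{weil}, they form a code of $Q^{k+1}\ge N$ points with inner products at most $2k/\sqrt Q$. By Lemma \ref{nec}(a), a universally optimal code would have $s\le3k/\sqrt n$, and so $Nn^{-k}\sqrt s\le\sqrt{3k}/K_k$. For large $K_k$ this contradicts Lemma \ref{large}.
\end{proof}

\subsection{Classification of small universally optimal codes}

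For every prime power $q$, the generalized quadrangles of order $(q,q^2)$ give codes with
\begin{equation}\label{GQ}
\text{dimension } q(q^2-q+1),\qquad\text{cardinality }(q+1)(q^3+1),\qquad s=q^{-2}.
\end{equation}
They were found by Cameron, Goethals and Seidel \cite{CGS} and are universally optimal \cite[Theorem 1.2]{CK}.

\begin{theorem}\label{class}
For every $\varepsilon>0$ there is $n_0$ such that, for $n\ge n_0$, the only universally optimal codes in $\Sp^{n-1}$ with $2\le N\le(1-\varepsilon)n^{4/3}$ points are the regular simplices centered at the origin $(N\le n+1)$ and the cross polytope $(N=2n)$.
\end{theorem}

\begin{remark}
The codes \eqref{GQ} show that $1-\varepsilon$ cannot be replaced by $1+\varepsilon$. We have not computed $n_0$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{class}]
The case $N\le2n$ is \cite[Theorem 1.2 and Proposition 1.4]{CK}. Suppose that universally optimal codes $C$ with $2n<N\le(1-\varepsilon)n^{4/3}$ exist for arbitrarily large $n$, and put $\lambda=N/n$. The largest prime $q\le n^{1/3}$ satisfies $q\sim n^{1/3}$. So \eqref{GQ} and Lemma \ref{nec}(a) give
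\begin{equation}\label{sbound}
s\le(1+o(1))n^{-2/3}.
\end{equation}
Hence $\lambda\sqrt s\le1-\varepsilon+o(1)$. If $\lambda\ge n^{1/4}$, this contradicts Lemma \ref{large} with $k=1$. We may therefore assume that $\lambda\le n^{1/4}$, and then $\lambda\sqrt s\to0$.

\smallskip
{\em Step 1: low moments.} Spherical $2$-designs exist for all $N\ge n+3$ \cite{Mim}. Comparing energies for $(1+t)^2$ by \eqref{poly}, we see that $C$ is a $2$-design. That is,
\begin{equation}\label{frame}
\sum_{y\in C}y=0,\qquad\sum_{y\in C}\ip vy^2=\lambda|v|^2\quad(v\in\R^n).
\end{equation}
Next take a tight frame of $\lfloor N/2\rfloor\ge n$ unit vectors (see \cite{Wal}), their negatives, and one more point if $N$ is odd. This configuration has $V_1,V_2,V_3\le1$. Repeated points do no harm, because polynomial potentials are continuous at $1$. Comparing energies for $(1+t)^3$ gives $V_3(C)\le7$.

\smallskip
{\em Step 2: the code is almost antipodal.} Let $B=\{x\in C:-x\notin C\}$ and $x\in B$. Let $-u<0$ be the least inner product of $x$ with a point of $C$. By Lemma \ref{nec}(b) it is attained at least twice. So \eqref{oneside}, with weight $1$ at the points where it is attained and $0$ elsewhere, gives $u^2\le1/2+s$.

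Let $\kappa$ be the sum of $|\ip xy|^3$ over the $y\in C$ with $\ip xy<0$. Use \eqref{oneside} with weights $\ip xy^2$ at these points. Together with \eqref{frame} it gives $\kappa^2\le u\kappa+s\lambda^2$. Hence $\kappa\le u+\lambda\sqrt s\le3/4$ for large $n$, and $\sum_{y\in C}\ip xy^3\ge1/4$. Antipodal pairs cancel in $\sum_xx^{\otimes3}$, so
\[
7\ge V_3(C)=\sum_{x\in B}\sum_{y\in C}\ip xy^3\ge|B|/4 .
\]
Thus $|B|\le28$.

In particular, $C$ contains a pair $\pm x$, and all its other points satisfy $|\ip xy|\le s$. By \eqref{frame} and \eqref{sbound}, $\lambda-2\le Ns^2\to0$. Writing $j=N-2n\ge1$, we obtain
\begin{equation}\label{jbound}
j\le3(ns)^2=O(n^{2/3}).
\end{equation}

\smallskip
{\em Step 3: the contacts.} Put $J=j+28$. Call an antipodal pair of $C$ {\em active} if one of its points has a contact, and let $\pm e_1,\dots,\pm e_m$ be the active pairs. By Lemma \ref{nec}(d), a point with a contact has at least $n-28$ contacts outside $B$. These lie in distinct active pairs, since $s>0$. It follows that $n-28\le m\le n+J$ and that at most $J$ pairs are inactive. It also follows that both points of an active pair have a contact, and so at least $n$ contacts.

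Define a symmetric $m\times m$ matrix $A$ by $A_{il}=1$ if $i\ne l$ and $|\ip{e_i}{e_l}|\ne s$, and $A_{il}=0$ otherwise. By the above, each row of $A$ has at most $J$ nonzero entries.

Let $H$ be the orthogonal complement of the span of $B$ and the inactive pairs. Then $\dim H\ge n-2J$. By \eqref{frame}, the map $v\mapsto(\ip v{e_l})_{l=1}^m$ multiplies inner products on $H$ by $\lambda/2$. The image $H'\subset\R^m$ of $H$ has codimension at most $3J$.

\smallskip
{\em Step 4: perturbations.} Choose signs $\sigma_{il}=\sigma_{li}$ with $\sigma_{il}\ip{e_i}{e_l}\ge0$. Consider the space of matrices
\[
\mathcal U=\{W\in\R^{m\times m}: W_{ii}=0,\ W_{il}=-\sigma_{il}W_{li}\ \text{for } i\ne l\},\qquad\dim\mathcal U=\binom m2,
\]
with the Hilbert--Schmidt inner product. Let $\mathcal V\subset\mathcal U$ consist of the matrices whose rows lie in $H'$ and add up to the zero vector. Its codimension in $\mathcal U$ is at most $3Jm+m\le4Jm$.

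Given $W\in\mathcal V$, let $v_i\in H$ be defined by $\ip{v_i}{e_l}=W_{il}$ for all $l$. Then $v_i\perp e_i$ and $\sum_iv_i=0$. Assign $v_i$ to both $e_i$ and $-e_i$, and zero to all other points of $C$. A contact between active pairs has the form $x=\pm e_i$, $y=\pm\sigma_{il}e_l$, and for it
\[
\ip{v_x}y+\ip x{v_y}=\pm(\sigma_{il}W_{il}+W_{li})=0 .
\]
For contacts involving $B$ this expression vanishes because $v_i\in H$. So Lemma \ref{nec}(c) applies and yields
\[
ns\sum_i|v_i|^2\le\sum_{i\ne l}(1-A_{il})\ip{v_i}{v_l}=-\sum_i|v_i|^2-\sum_{i,l}A_{il}\ip{v_i}{v_l}.
\]
Therefore
\begin{equation}\label{neg}
\ip W{AW}\le-ns\,\|W\|^2\qquad(W\in\mathcal V).
\end{equation}

\smallskip
{\em Step 5: a trace computation.} The space $\mathcal U$ has an orthonormal basis of matrices supported on two positions $(i,l)$ and $(l,i)$. Distinct rows of such a matrix are orthogonal, and $A$ has zero diagonal. So the form $\ip W{AW}$ has trace zero on $\mathcal U$.

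The operator $W\mapsto AW$ on $\R^{m\times m}$ has Hilbert--Schmidt norm $\sqrt m\,\|A\|\le m\sqrt J$. By the Cauchy--Schwarz inequality, the trace of the form on the orthogonal complement of $\mathcal V$ in $\mathcal U$ is at most $\sqrt{4Jm}\cdot m\sqrt J$. Together with \eqref{neg} this gives
\[
ns\Big(\binom m2-4Jm\Big)\le2Jm^{3/2}.
\]
By \eqref{jbound} we have $J=o(n)$, $m\sim n$ and $J\le29j\le87(ns)^2$. Hence $ns=O((ns)^2/\sqrt n)$. So $s$ is at least a positive constant times $n^{-1/2}$, which contradicts \eqref{sbound}.
\end{proof}

\end{document}
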